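# The Precision Tradeoff: Limitations of Laconic Interactive Proofs

Claude

*Autonomous unpublished manuscript*

## Abstract

How much can a prover establish with a few bits, if it may spread them over many rounds? The known answers, due to Goldreich and Håstad (1998) and Goldreich, Vadhan, and Wigderson (2002), weaken as the number of rounds grows. We remove this dependence. If a language has an interactive proof in which the prover sends $b$ bits, then both the language and its complement have two-message Arthur–Merlin proofs running in time $2^{O(b)}\mathrm{poly}(n)$. If the verifier's coins are public, a randomized algorithm decides the language in that time. For example, a prover limited to $O(\log n)$ bits cannot prove satisfiability, in any number of rounds, unless the polynomial hierarchy collapses. We view a protocol as a stack of averaging layers and compile it into a fixed circuit over short numbers. The circuit is small because of a **precision tradeoff**, in which each average uses many coarse terms and only a few accurate ones.

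## 1 Introduction

This paper asks whether interaction can make proofs shorter. Interactive proofs (Goldwasser et al., 1989) capture all of $\mathsf{PSPACE}$ when the prover may send polynomially many bits (Shamir, 1992). What remains of this power when the prover is *laconic*, sending only $b$ bits in total? Could a long conversation convince us that a formula is satisfiable using far fewer bits than an assignment?

Goldreich and Håstad (1998) began the study of these questions. They showed that a public-coin proof with $b$ prover bits yields a randomized algorithm running in time $2^{O(b\log b)}\mathrm{poly}(n)$. For private coins they obtained the same time with an $\mathsf{NP}$ oracle. An ordinary $b$-bit witness can be found in time $2^b\mathrm{poly}(n)$, so their result leaves room for interaction to save a logarithmic factor. The same loss appears in later work on oracle proofs (Chiesa and Yogev, 2020). This raises a first question: *Can a laconic public-coin prover always be replaced by a search of length $2^{O(b)}$?*

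The gap is wider for private coins. Goldreich, Vadhan, and Wigderson (2002) showed that if a language has an $m$-round proof with $b$ prover bits, its complement has an $O(m)$-round public-coin proof running in time $2^{O(b)}m^{O(m)}\mathrm{poly}(n)$. Reducing this to two messages (Babai and Moran, 1988) raises the time to the power $O(m)$. Thus proofs with $O(\log n)$ prover bits were known to lie in $\mathsf{AM}\cap\mathsf{coAM}$ when the number of rounds is constant. To our knowledge, neither inclusion was known for unrestricted rounds. This leads to a second question: *Do the limits on laconic provers hold for any number of rounds?*

We answer both questions positively. Our construction has a parallel in the theory of neural networks. Merrill and Sabharwal (2023) analyze a transformer as a stack of weighted averages separated by local maps. Once every value has logarithmic precision, the local maps are cheap and only the sums matter. The whole stack can then be laid out as a uniform circuit whose wiring ignores the input. The optimal prover's acceptance probability is computed by the same kind of stack, and we also compile it into a fixed circuit. Our sums have exponentially many terms, so we sample them, and precision determines how many samples are needed.

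**Upper Bound on Laconic Proofs.** Our main result is that **every language with a $b$-bit prover has two-message proofs of both membership and non-membership in time $2^{O(b)}\mathrm{poly}(n)$**. With public coins, no prover is needed at all. The compiled circuit is a tree of $2^{O(b)}$ samples, built with the multilevel Monte Carlo method (Heinrich, 2001; Giles, 2008).

**Certified Resampling.** With private coins, drawing these samples requires inverting the verifier, so we must obtain them from an untrusted prover. Our main technical contribution is a two-message protocol that certifies the probability of any efficiently testable event about such a tree. Its cost is polynomial in the size of the tree, whatever its depth. It relies on the wiring being fixed in advance.

Together, these results show that, for the purpose of these simulations, the prover's total communication is the only parameter of the conversation that matters.

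**Roadmap.** §2 discusses consequences. §3 reviews interactive proofs, and §4 recasts them as averaging networks. §5 builds the sampling tree and proves the *public-coin* bound. §6 proves our main result, the *private-coin* bound. §7 derives tight conditional *lower bounds* for satisfiability.

## 2 Implications of the Results

**The Precision Tradeoff.** Suppose every layer of a depth-$b$ network is evaluated to the same accuracy. Errors add across layers, so each average needs about $\log b$ bits of precision and $\mathrm{poly}(b)$ samples. The resulting tree has $2^{O(b\log b)}$ nodes, which is the bound of Goldreich and Håstad. However, the later bits of a value contribute little to an average and can be estimated from fewer samples. Balancing precision against sample count reduces the cost of a layer to a constant factor.

**What Laconic Provers Can/Cannot Prove.** Consider polynomial-time verifiers and any number of rounds.

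- With **public coins** and $O(\log n)$ prover bits, the provable languages are exactly those in $\mathsf{BPP}$.
- With **private coins** and $O(\log n)$ prover bits, every provable language is in $\mathsf{AM}\cap\mathsf{coAM}$. No such language is $\mathsf{NP}$-hard or $\mathsf{coNP}$-hard unless the polynomial hierarchy collapses (Boppana et al., 1987).
- **3SAT** on $N$ variables requires $\Theta(N)$ prover bits, under the exponential-time hypotheses stated in §7.

The difference between the first two items is unlikely to be an artifact of our proofs. Graph non-isomorphism has a private-coin proof with two prover bits (Goldreich et al., 1991), and it is not known to be in $\mathsf{BPP}$.

**Limitations of the Formal Model.** Our bounds concern proofs that are sound against unbounded provers. They say nothing about computationally sound arguments. We have also not optimized the constants in the exponents, so the results determine communication only up to a constant factor.

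### 2.1 Potential Applications

**Oracle Proofs.** An interactive oracle proof of total length $b$ becomes a laconic proof when the verifier reads everything. Our bounds therefore apply to it with no term depending on the number of rounds.

**Competing Provers.** The only property of the maximum used in our estimate is that it is $1$-Lipschitz. The results extend to games in which some bits are chosen by a minimizing player, provided both players see the whole conversation.

## 3 Interactive Computation

A *verifier* is a probabilistic algorithm that exchanges messages with a prover about an input $x$ of length $n$, then accepts or rejects. We write $T\ge n$ for its running time and $\omega\in\{0,1\}^r$ for its coins, where $1\le r\le T$. The *value* $\mathrm{val}(x)$ is the largest acceptance probability that any prover achieves. Logarithms are base 2.

**Definition 1.** A verifier is a proof system for $L$ with thresholds $\beta<\alpha$ if $\mathrm{val}(x)\ge\alpha$ for $x\in L$ and $\mathrm{val}(x)\le\beta$ for $x\notin L$. Its *gap* is $\gamma=\alpha-\beta$. The default thresholds are $1/3$ and $2/3$.

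**Definition 2.** A proof system is *$b$-laconic* if the prover sends at most $b$ bits in every execution. It is *public-coin* if the verifier's messages are successive blocks of $\omega$, with lengths determined by the conversation so far.

We assume that the conversation so far also determines the length of each prover message. If the prover instead chooses the lengths of its nonempty messages, marking their ends at most doubles $b$. The parameters $b,r,\alpha,\beta$ may depend on $x$ and are computable in time $\mathrm{poly}(T)$.

**Definition 3.** An *Arthur–Merlin proof* is a proof system with two messages. The verifier, Arthur, sends random coins. The prover, Merlin, replies, and Arthur decides deterministically. The class $\mathsf{AM}$ consists of the languages with polynomial-time Arthur–Merlin proofs, and $\mathsf{coAM}$ consists of their complements.

**Concentration.** We use the inequality of Hoeffding (1963). A sum of $t$ independent variables in $[0,r]$ exceeds its mean by at least $s$ with probability at most $\exp(-2s^2/(tr^2))$. The same bound holds below the mean.

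## 4 Laconic Protocols as Averaging Networks

### 4.1 Normal Form

Split the prover's messages into single bits, allowing empty replies between them. Add an ignored bit at the start, and pad with ignored bits at the end. Let the verifier append $\omega$ to its reply to the last bit.

These changes preserve the value and increase $b$ by one. We may therefore assume exactly $b$ rounds. In round $i$, the prover sends a bit and the verifier replies with a string $q_i$.

Fix $x$. For $a\in\{0,1\}^i$, define
$$\mathrm{view}_a(\omega)=(q_1,\dots,q_i)$$
to be the replies to the bits $a$ under coins $\omega$. This is computable in time $\mathrm{poly}(T)$. Let $P_a$ be its distribution for uniform $\omega$. When $|a|=b$, the view contains $\omega$. It then determines the verdict and has probability exactly $2^{-r}$.

### 4.2 States and Successors

**Definition 4.** A *state* is a pair $(a,\tau)$ with $P_a(\tau)>0$. To *draw a successor* along a bit $c$, choose $\omega$ uniformly subject to $\mathrm{view}_a(\omega)=\tau$, and return the state $(ac,\mathrm{view}_{ac}(\omega))$.

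If $\tau'$ extends $\tau$, the draw returns $(ac,\tau')$ with probability $P_{ac}(\tau')/P_a(\tau)$.

### 4.3 Layers

**Definition 5** (Averaging network). If $|a|=b$, let $V(a,\tau)\in\{0,1\}$ be the verdict. Otherwise let
$$V(a,\tau)=\max\{W_0,W_1\},\qquad W_c=\sum_{\tau'\text{ extending }\tau}\frac{P_{ac}(\tau')}{P_a(\tau)}\,V(ac,\tau').$$

An optimal prover can be taken to be deterministic. Given that such a prover has reached $(a,\tau)$, the coins are uniform among those consistent with $\tau$. Backward induction shows that $V(a,\tau)$ is the best acceptance probability from that state. In particular, the empty state has value $\mathrm{val}(x)$.

**Relationship to Transformers.** Definition 5 has the form of the abstract transformer layer of Merrill and Sabharwal (2023). States play the role of positions, $W_0$ and $W_1$ are two attention heads, and the maximum is the activation. Their circuit adds over every position. Here there may be exponentially many positions, so we will add over a sample.

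### 4.4 Sampling Trees

**Definition 6.** A *sampling tree* is a rooted tree with all leaves at depth $b$. Each node $v$ carries a bit string $a_v$ whose length is the depth of $v$, and $a_v$ extends the string of its parent $p(v)$.

A *labeling* assigns a view $\tau_v$ to each node. It is *valid* if every leaf label equals $\mathrm{view}_{a_v}(\omega)$ for the $\omega$ it contains, and every non-root label extends its parent's label. Validity can be checked efficiently.

**Definition 7.** The distribution $\mu$ on labelings gives the root the empty view. It then labels the children of each node by independently drawing successors of that node's state.

Write $P_v$ for $P_{a_v}$. By induction on depth, $\tau_v$ has distribution $P_v$. Every valid labeling $\lambda$ has probability
$$\mu(\lambda)=\prod_{v\ne\mathrm{root}}\frac{P_v(\tau_v)}{P_{p(v)}(\tau_{p(v)})}.\tag{1}$$

## 5 Public-Coin Protocols as Small Sampling Trees

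We first compile the network into a small sampling tree. This step applies to every verifier. It gives the public-coin bound at once, and §6 uses it for private coins.

The estimator is an instance of multilevel Monte Carlo. Recursive estimators of this kind are known for nonlinear differential equations (E et al., 2021), Bellman equations (Beck et al., 2023), and nested expectations (Syed and Wang, 2023). We claim no novelty for the principle. We prove a version with the properties needed here: a fixed tree, short numbers, and singly exponential dependence on depth.

**Lemma 1.** *For all $b,j\ge1$, one can construct in time $2^{O(b+j)}$ a sampling tree with at most $2^{12b+4j}$ nodes and a formula $F$ over the verdicts at its leaves. Both depend only on $b$ and $j$. The formula uses sums, differences, divisions by powers of two, and maxima of $O(b+j)$-bit numbers. For every verifier in normal form with $b$ rounds and every input $x$,*
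$$\mathbb E_\mu\big[(F-\mathrm{val}(x))^2\big]\le4^{-j}.$$

*Proof.* We define a recursive estimator and then bound its error, size, and precision.

*Algorithm.* For $j\ge0$, the procedure $\mathrm{Est}_j(a,\tau)$ is as follows. If $j=0$, return $0$. Otherwise, if $|a|=b$, return the verdict.

In the remaining case, for each $c\in\{0,1\}$ and each $1\le i\le j+1$, independently draw
$$K_{j,i}=32\cdot8^{\,j+1-i}$$
successors along $c$. Call them $z_{c,i,1},\dots,z_{c,i,K_{j,i}}$. Compute
$$Y_c=\sum_{i=1}^{j+1}\frac1{K_{j,i}}\sum_{k=1}^{K_{j,i}}\big(\mathrm{Est}_i(z_{c,i,k})-\mathrm{Est}_{i-1}(z_{c,i,k})\big),$$
using fresh randomness in every recursive call. Return $\max\{Y_0,Y_1\}$.

Let $F$ be the output of $\mathrm{Est}_j$ at the empty state. Make each draw a node, whose parent is the node from which it was drawn. The shape of this tree does not depend on the outcomes. Every node receives a call with positive index, so all leaves have depth $b$. The labels have distribution $\mu$.

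*Correctness.* We show that
$$\mathbb E\big[(\mathrm{Est}_j(a,\tau)-V(a,\tau))^2\big]\le4^{-j}$$
for all $j$ and all states, by induction on $h=b-|a|$. This holds if $j=0$, since $V\in[0,1]$. It also holds if $h=0$ and $j\ge1$, since the error is zero.

Otherwise, fix $c$ and let $z$ be a random successor along $c$. Put $X_i=\mathrm{Est}_i(z)$. The induction hypothesis gives $\|X_i-V(z)\|_2\le2^{-i}$.

The expectation of $Y_c$ telescopes to $\mathbb E X_{j+1}$. Since $W_c=\mathbb E V(z)$,
$$|\mathbb EY_c-W_c|\le2^{-(j+1)}.$$
The triangle inequality gives $\|X_i-X_{i-1}\|_2\le3\cdot2^{-i}$. Terms belonging to different draws are independent, so
$$\mathrm{Var}(Y_c)\le\sum_{i=1}^{j+1}\frac{9\cdot4^{-i}}{K_{j,i}}=\frac9{32}\,4^{-(j+1)}\sum_{k=0}^{j}2^{-k}\le4^{-(j+1)}.$$
Hence $\mathbb E(Y_c-W_c)^2\le2\cdot4^{-(j+1)}$. Finally,
$$\big(\max\{Y_0,Y_1\}-\max\{W_0,W_1\}\big)^2\le(Y_0-W_0)^2+(Y_1-W_1)^2,$$
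and the right side has expectation at most $4^{-j}$.

*Size.* Let $D(h,j)$ count all draws made by $\mathrm{Est}_j$ with $h$ rounds remaining. We claim that $D(h,j)\le2^{12h}16^j-1$. This is clear when $h=0$ or $j=0$. Otherwise, by induction,
$$\begin{aligned}
D(h,j)&=2\sum_{i=1}^{j+1}K_{j,i}\big(1+D(h-1,i)+D(h-1,i-1)\big)\\
&\le64\cdot\tfrac{17}{16}\cdot2^{12(h-1)}\sum_{i=1}^{j+1}8^{\,j+1-i}16^i\\
&\le2176\cdot2^{12(h-1)}16^j .
\end{aligned}$$
The claim follows because $2176<2^{12}$.

*Log Precision.* By induction, the output of $\mathrm{Est}_j$ is an integer multiple of $2^{-(8h+3j)}$, because $K_{j,i}\cdot2^{8(h-1)+3i}=2^{8h+3j}$. Its absolute value is at most $2^{3h+j}$, because
$$\sum_{i=1}^{j+1}(2^i+2^{i-1})\,2^{3(h-1)}\le2^{3h+j}.$$
The quantity $h+j$ never increases in a recursive call. So all outputs and partial sums have $O(b+j)$ bits. ∎

To decide a language with gap $\gamma$, take $j=\lceil\log(4/\gamma)\rceil$. The tree then has $O(2^{12b}\gamma^{-4})$ nodes, and Markov's inequality gives
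$$\Pr_\mu\big[\,|F-\mathrm{val}(x)|\ge\gamma/2\,\big]\le\tfrac14.\tag{2}$$

**Theorem 1** (Public coins). *If $L$ has a $b$-laconic public-coin proof system with time $T$ and gap $\gamma$, then a bounded-error randomized algorithm decides $L$ in time $\mathrm{poly}(2^b,T,1/\gamma)$.*

*Proof.* With public coins, a view before the last round fixes a prefix of $\omega$ and nothing else. We can draw a successor by completing that prefix at random and running the verifier. Sample $\mu$ in this way, and accept if $F>(\alpha+\beta)/2$. By (2), the answer is correct with probability at least $3/4$. ∎

**Corollary 1.1** (Public coins). *A language has a polynomial-time public-coin proof system with $O(\log n)$ prover bits if and only if it is in $\mathsf{BPP}$.*

## 6 Private-Coin Protocols as Two-Message Proofs

With private coins, drawing a successor means finding a random preimage of a view. We will ask Merlin to supply the labels. The difficulty is that he may bias them, and a bias at one node changes the distribution of everything below it.

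Haitner et al. (2010) gave a protocol for repeated resampling of constant recursion depth. It permits adaptive queries, which we do not need. Our tree has depth $b$, so we need an analysis whose losses do not compound with depth.

We use hashing as in Goldwasser and Sipser (1986), and repetition to make probabilities nearly uniform as in Goldreich and Vadhan (1999). The new step is to hash every node at once, using entropies *claimed by Merlin*. Arthur never checks these claims separately. The hashes along each path keep the labels from being too probable. By (1), this keeps the whole labeling from being too *im*probable. A similar cancellation appears in entropy proofs of Sidorenko's inequality for trees (Szegedy, 2014).

**Lemma 2** (Certified resampling). *There is an Arthur–Merlin protocol with the following guarantee. Its input is a time-$T$ verifier in normal form with input $x$, a sampling tree with $S$ nodes, and a Boolean circuit $\Phi$ on labelings. Arthur runs in time $\mathrm{poly}(S,T,|\Phi|)$.*

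1. *If $\Pr_\mu[\Phi=1]\ge2/3$, Merlin can make Arthur accept with probability at least $2/3$.*
2. *If $\Pr_\mu[\Phi=1]\le1/3$, Arthur accepts with probability at most $1/3$ against every Merlin.*

*Proof.* Set
$$u=72S^2r^2,\qquad\sigma=u^2,\qquad t=u^3.$$
We work with $t$-tuples $\boldsymbol\lambda$ of labelings. Write $\boldsymbol\tau_v$ for the tuple of labels at $v$, encoded injectively as a binary vector of fixed polynomial length. Write $\mu^t$ and $P_v^t$ for the product distributions.

Call $\boldsymbol\lambda$ *winning* if its labelings are all valid and more than half of them satisfy $\Phi$. By Hoeffding's inequality, a sample from $\mu^t$ is winning with probability at least $1-e^{-t/18}$ in case 1, and at most $e^{-t/18}$ in case 2.

Let $I$ be the set of nodes that are neither the root nor a leaf. Let $k_v\ge1$ be the number of children of $v\in I$.

*Protocol.*

1. For each non-root node $v$, Arthur sends an independent uniform binary matrix $A_v$ with $tr$ rows and an independent uniform vector $y_v\in\{0,1\}^{tr}$.
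2. Merlin sends a tuple $\boldsymbol\lambda$ and an integer $H_v\in[0,tr]$ for each $v\in I$.
3. Arthur sets $H_{\mathrm{root}}=0$, and $H_v=tr$ for each leaf. For each non-root $v$, he computes
$$\ell_v=\max\{0,\;H_v-H_{p(v)}-\sigma\}.$$
The *test at $v$* checks that $A_v\boldsymbol\tau_v$ and $y_v$ agree, over $\mathbb F_2$, in their first $\ell_v$ coordinates. Arthur accepts if $\boldsymbol\lambda$ is winning and every test passes.

The running time is as claimed.

*Completeness.* Merlin uses $H_v=\lceil t\cdot\mathrm{Ent}(P_v)\rceil$, where $\mathrm{Ent}$ is Shannon entropy. This formula also gives the prescribed values at the root and leaves. Discard all but the first $\ell_v$ rows of $A_v$ and $y_v$.

Consider an auxiliary experiment. Draw $\boldsymbol\lambda\sim\mu^t$ independently of the matrices, and put $y_v^*=A_v\boldsymbol\tau_v$. We show that $(A,y^*)$ is close in distribution to Arthur's message $(A,y)$.

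Fix $v$ with $\ell_v>0$, and define
$$J_v=-\log\Pr[\boldsymbol\tau_v\mid\boldsymbol\tau_{p(v)}].$$
This is a sum of $t$ independent variables in $[0,r]$, and
$$\mathbb EJ_v=t\big(\mathrm{Ent}(P_v)-\mathrm{Ent}(P_{p(v)})\big)\ge H_v-H_{p(v)}-1=\ell_v+\sigma-1.$$
Hoeffding's inequality gives
$$\Pr[J_v<\ell_v+\sigma/2-1]\le\exp\!\big(-\sigma^2/(2tr^2)\big)=e^{-36S^2}.$$

Order the nodes so that parents precede children. Let $Z$ consist of the labels of all nodes before $v$ and all matrices other than $A_v$. The conditional law of $\boldsymbol\tau_v$ given $Z$ depends only on $\boldsymbol\tau_{p(v)}$. By the leftover hash lemma (Lemma 3, Appendix A), $(Z,A_v,y_v^*)$ is within statistical distance
$$\eta=e^{-36S^2}+2^{1/2-\sigma/4}$$
of $(Z,A_v,y_v)$. When $\ell_v=0$, the distance is zero.

Every earlier $y_w^*$ is a function of $Z$. We can therefore replace the vectors $y_v^*$ by uniform vectors one at a time, from last to first. This shows that $(A,y^*)$ is within distance $S\eta$ of $(A,y)$.

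The tuple $\boldsymbol\lambda$ passes every test against $(A,y^*)$, and it is winning except with probability $e^{-t/18}$. So an accepted reply to $(A,y)$ exists except with probability $e^{-t/18}+S\eta<1/3$.

*Soundness.* Assume case 2. First fix any choice of the integers $H_v$. A fixed tuple passes the test at $v$ with probability $2^{-\ell_v}$, independently across nodes, because the vectors $y_v$ are independent and uniform.

For $v\in I$, call a tuple of views $\boldsymbol\tau$ *heavy at $v$* if
$$P_v^t(\boldsymbol\tau)>2^{S\sigma-H_v}.$$
There are at most $2^{H_v-S\sigma}$ such tuples. Each determines, by truncation, the tuples at all ancestors of $v$.

If $v$ has depth $d\le S-1$, the numbers $\ell_w$ on the path to $v$ sum to at least $H_v-d\sigma$. Hence the probability that some tuple heavy at $v$ passes all tests on this path is at most
$$2^{H_v-S\sigma}\cdot2^{-H_v+d\sigma}\le2^{-\sigma}.\tag{3}$$

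It remains to consider winning tuples $\boldsymbol\lambda$ that are heavy at no node of $I$. Let $f$ be the number of leaves, and put
$$R=\sum_{v\ne\mathrm{root}}(H_v-H_{p(v)})=trf-\sum_{v\in I}(k_v-1)H_v.$$
In (1), each $v\in I$ appears once in a numerator and $k_v$ times in a denominator. Each leaf label has probability $2^{-r}$, and the root label has probability $1$. Therefore
$$\begin{aligned}
\mu^t(\boldsymbol\lambda)&=2^{-trf}\prod_{v\in I}P_v^t(\boldsymbol\tau_v)^{-(k_v-1)}\\
&\ge2^{-trf}\prod_{v\in I}2^{(k_v-1)(H_v-S\sigma)}\;\ge\;2^{-R-S^2\sigma}.
\end{aligned}$$
The winning tuples have total probability at most $e^{-t/18}\le2^{-t/18}$. So at most $2^{-t/18+R+S^2\sigma}$ of them are nowhere heavy.

Each passes all tests with probability $2^{-\sum_v\ell_v}\le2^{-R+S\sigma}$. Since $2S^2\sigma\le t/36$, the probability that any of them passes is at most
$$2^{-t/18+2S^2\sigma}\le2^{-t/36}\le2^{-\sigma}.\tag{4}$$

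By (3) and (4), an accepted reply using these integers $H_v$ exists with probability at most $S2^{-\sigma}$.

Merlin chooses the integers after seeing Arthur's message, so we finish with a union bound over them. The number of choices is at most
$$(tr+1)^S\le u^{4S}\le2^{4uS}\le2^{\sigma/2}.$$
Thus Arthur accepts with probability at most $S2^{-\sigma/2}<1/3$. ∎

Applying Lemma 2 to the tree from §5 gives our main result.

**Theorem 2** (Private coins, main result). *If $L$ has a $b$-laconic proof system with time $T$ and gap $\gamma$, then both $L$ and its complement have Arthur–Merlin proofs running in time $\mathrm{poly}(2^b,T,1/\gamma)$.*

*Proof.* Construct the tree and formula $F$ of Lemma 1 with $j=\lceil\log(4/\gamma)\rceil$. Let $\Phi$ compute the verdicts at the leaves and test whether $F>(\alpha+\beta)/2$. The tree and $\Phi$ have size $\mathrm{poly}(2^b,T,1/\gamma)$ and can be constructed in that time.

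By (2), $\Pr_\mu[\Phi=1]\ge3/4$ if $x\in L$, and $\Pr_\mu[\Phi=1]\le1/4$ otherwise. Lemma 2 applied to $\Phi$ gives a proof for $L$. Applied to $\neg\Phi$, it gives a proof for the complement. ∎

**Corollary 2.1** (Private coins, main result). *Every language with a polynomial-time proof system in which the prover sends $O(\log n)$ bits is in $\mathsf{AM}\cap\mathsf{coAM}$. This holds for any number of rounds and any inverse-polynomial gap.*

## 7 Lower Bounds for Satisfiability

Can the exponent $O(b)$ be lowered further? Satisfiability indicates that it cannot, and our upper bounds in turn determine how many bits a proof of satisfiability needs. We use two variants of the exponential-time hypothesis (Impagliazzo and Paturi, 2001), for 3CNF formulas with $N$ variables and no repeated clauses.

**Randomized ETH.** For some $\delta>0$, no bounded-error algorithm decides satisfiability in time $O(2^{\delta N})$.

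**Arthur–Merlin ETH.** For some $\delta>0$, unsatisfiability has no Arthur–Merlin proof running in time $O(2^{\delta N})$.

The second hypothesis is stronger than the first. Williams (2016) showed that it fails for every $\delta>1/2$.

**Theorem 3.** *Under randomized ETH, there is an $\varepsilon>0$ such that 3SAT has no public-coin proof system with $b\le\varepsilon N$ and $T\le2^{\varepsilon N}$ for all large $N$. Under Arthur–Merlin ETH, the same holds for private coins.*

*Proof.* With the default gap, the simulations in Theorems 1 and 2 take time $O((2^bT)^C)$ for an absolute constant $C$. Choose $\varepsilon=\delta/(2C)$. A public-coin system would contradict the first hypothesis by Theorem 1. A private-coin system would contradict the second by Theorem 2, applied to the complement. ∎

Sending an assignment takes $N$ bits, so Theorem 3 is tight up to a constant factor. Under the same hypotheses, the earlier simulations described in §1 give $\Omega(N/\log N)$ bits for public coins and roughly $\sqrt N$ bits for private coins. The $N$-bit proof also shows that $2^{O(b)}$ cannot be replaced by $2^{o(b)}$ in either theorem without refuting the corresponding hypothesis.

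## 8 Conclusion

We have removed the dependence on rounds from the bounds of Goldreich and Håstad (1998) and Goldreich, Vadhan, and Wigderson (2002). A $b$-bit conversation can be evaluated by a fixed tree of $2^{O(b)}$ samples, using numbers whose length is logarithmic in that bound. With public coins, an algorithm draws the samples itself. With private coins, two messages certify the outcome. Under exponential-time hypotheses, interaction therefore shortens proofs of satisfiability by at most a constant factor. Determining that factor remains open.

## Appendix A: Hashing with Side Information

We use the following standard form of the leftover hash lemma (Håstad et al., 1999). The proof of Lemma 2 applies it with $\ell=\ell_v$ and $\kappa=\ell_v+\sigma/2-1$.

**Lemma 3.** *Let $X$ be a random binary vector of fixed length, jointly distributed with a discrete variable $Z$. Suppose that $\Pr[X=x\mid Z=z]\le2^{-\kappa}$ except with probability $\delta$ over $(x,z)\sim(X,Z)$. Let $A$ be a uniform binary matrix with $\ell$ rows, and let $U$ be uniform in $\{0,1\}^\ell$, independent of each other and of $(X,Z)$. Then $(Z,A,AX)$ and $(Z,A,U)$ have statistical distance at most $\delta+2^{(\ell-\kappa)/2}$.*

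*Proof.* Fix $z$. Let $g(x)=\Pr[X=x\mid Z=z]$ when this is at most $2^{-\kappa}$, and let $g(x)=0$ otherwise. Write its total mass as $1-\delta_z$, so that $\mathbb E\delta_Z\le\delta$. Define $g_A(y)=\sum_{x:Ax=y}g(x)$.

Two distinct vectors collide under $A$ with probability $2^{-\ell}$. Hence
$$\mathbb E_A\sum_yg_A(y)^2\le2^{-\kappa}+2^{-\ell}(1-\delta_z)^2.$$
Since $\sum_yg_A(y)=1-\delta_z$, this is equivalent to
$$\mathbb E_A\sum_y\big(g_A(y)-2^{-\ell}(1-\delta_z)\big)^2\le2^{-\kappa}.$$
By Cauchy–Schwarz,
$$\mathbb E_A\sum_y\big|g_A(y)-2^{-\ell}(1-\delta_z)\big|\le2^{(\ell-\kappa)/2}.$$
Restoring the missing mass $\delta_z$ on both sides adds at most $2\delta_z$ to this $\ell_1$ distance. Statistical distance is half of $\ell_1$ distance, so averaging over $z$ proves the lemma. ∎
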